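# A UNIVERSAL SYLOW SUBGROUP FOR NUMBER FIELDS AND FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

MR Classification: 12E30, 11R32

## Table of Contents

Introduction
1. Traces
2. Embedding Problems with Abelian Kernel
3. From Cycles to Points
4. Prescribed Ramification
5. Split Quotients
6. Sylow Subgroups as Limits of Generic Sequences

## Introduction

A. BACKGROUND AND MOTIVATION. Infinite Galois groups are often identified through their finite embedding problems. The method works best when all obstructions to solving these problems are local. Haran, Jarden, and Pop call the resulting objects projective group structures, and in [HJP1] they match them with fields that satisfy a local-global principle. The leading arithmetic example is the field $K_{\mathrm{tot},S}$ of totally $S$-adic numbers over a number field $K$. Its absolute Galois group is a free product of local Galois groups ([Pop], [HJP2]). This identifies the kernel in the exact sequence
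$$1\to \mathrm{Gal}(K_{\mathrm{tot},S})\to \mathrm{Gal}(K)\to \mathrm{Gal}(K_{\mathrm{tot},S}/K)\to 1 .$$

The quotient is harder. Class groups of all finite subextensions intervene in its structure, and listing its finite images is a form of the inverse Galois problem. It is therefore natural to ask for its Sylow subgroups.

For the absolute Galois group of an $\ell$-adic field, that question was raised by Serre and answered by Labute [Lab]. For number fields the closest earlier work is that of Bary-Soroker, Jarden, and Neftin [BJN]. They write an $\ell$-Sylow subgroup of $\mathrm{Gal}(K)$ as $F\rtimes\mathbb Z_\ell$ with $F$ free pro-$\ell$, solve its split embedding problems, and study the action modulo the Frattini subgroup of $F$. This does not determine an isomorphism type.

Here we determine the $\ell$-Sylow subgroups of $\mathrm{Gal}(K_{\mathrm{tot},S}/K)$ up to isomorphism, when $S$ contains the primes above $\ell$ and a mild condition on roots of unity holds. The answer is constructed from finite $\ell$-groups alone. It depends on $K$ only through one integer, and it is the same for number fields and for function fields. For example, the following four groups have isomorphic $3$-Sylow subgroups:

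- the Galois group of the maximal extension of $\mathbb Q$ unramified at $3$;
- $\mathrm{Gal}(\mathbb Q_{\mathrm{tot},3}/\mathbb Q)$;
- the Galois group of the maximal separable extension of $\mathbb F_2(t)$ in which $\infty$ splits completely;
- the corresponding group for $\mathbb F_5(t)$.

The result falls short of describing the Sylow subgroups of $\mathrm{Gal}(K)$ itself, of which our groups are quotients. Ramification at $\ell$ is excluded, and so is $\ell=2$.

B. THE MAIN THEOREM. Fix an odd prime $\ell$. Let $K$ be a global field with $\mathrm{char}(K)\ne\ell$. A **prime** is a nonarchimedean place. Let $S_0\subseteq S$ be finite sets of primes of $K$. Let $M$ be the maximal separable extension of $K$ in which the primes of $S$ are unramified and those of $S_0$ split completely. We assume throughout:

(H1) $S$ contains all primes above $\ell$.

(H2) $\mu_\ell\not\subseteq M$.

(H3) $[M\cap K(\mu_{\ell^\infty}):K]$ is prime to $\ell$.

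Let $\ell^w$ be the number of roots of unity of $\ell$-power order in $K(\mu_\ell)$. For function fields, (H2) forces $S_0\neq\emptyset$.

For a number field with a prime above $\ell$ that is unramified over $\mathbb Q$, (H1) implies (H2), (H3), and $w=1$. The conditions also hold for $K=\mathbb F_q(t)$ and $S=S_0=\{\infty\}$ if $q\not\equiv0,1\bmod\ell$. In that case $\ell^w$ is the $\ell$-part of $q^{\ell-1}-1$, so every $w\ge1$ occurs.

MAIN THEOREM:

(a) *For each $w\ge1$ there exist generic sequences of marked groups, and all of them have the same inverse limit $\Gamma_{\ell,w}$ up to isomorphism. Distinct values of $w$ give nonisomorphic groups.*

(b) *Under (H1)–(H3), every $\ell$-Sylow subgroup of $\mathrm{Gal}(M/K)$ is isomorphic to $\Gamma_{\ell,w}$.*

We now define the terms in (a). For $n\ge1$ consider the pro-$\ell$ group
$$\Delta_n=\langle\tau,\sigma\mid\sigma\tau\sigma^{-1}=\tau^{1+\ell^n}\rangle .$$
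Each of its open subgroups is isomorphic to some $\Delta_{n'}$ with $n'\ge n$. The subgroup $\langle\tau\rangle$ is characteristic. A homomorphism on $\Delta_n$ is **ramified** if it does not kill $\tau$.

A **marked group** is a finite $\ell$-group $Q$ with a finite family of ramified homomorphisms $t_j\colon\Delta_{n_j}\to Q$, $j\in J$, where $n_j\ge w$. Each $t_j$ is given up to conjugation and up to automorphisms of its source.

A **cycle** for $t_j$ and an epimorphism $G\to Q$ is a formal sum $\sum_i m_i(U_i,t_{ji})$, where $U_i$ is an open subgroup of $\Delta_{n_j}$ and $t_{ji}\colon U_i\to G$ lifts $t_j$. Its degree is $\sum_i m_i(\Delta_{n_j}:U_i)$. If the kernel is abelian and the degree is $1$ modulo its exponent, the cycle has a **trace**. This is a lift of $t_j$ defined on all of $\Delta_{n_j}$ (Construction 1.2).

Let $G$ and $Q$ be marked groups. An epimorphism $G\to Q$ with kernel $N$ is a **refinement** if there are a positive integer $d\equiv1\bmod\ell|G|$, cycles $z_j$ for $j\in J$, and finitely many ramified homomorphisms $t'_k\colon\Delta_{n'_k}\to G$ such that:

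(1a) $z_j=\sum_i m_{ji}(U_{ji},t_{ji})$ is a cycle for $t_j$ of degree $d$, with all $m_{ji}$ positive and prime to $\ell$.

(1b) $t'_k(\tau)\in N$ for each $k$.

(1c) The marking of $G$ consists of the $t'_k$ and of those $t_{ji}$ that are ramified.

(1d) Let $N^*$ be the normal subgroup of $G$ generated by $[N,N]$ and the $t'_k(\tau)$. Then $G/N^*\to Q$ has a homomorphic section $s$ with $s\circ t_j=\mathrm{Tr}(z_j)$ for all $j$.

A sequence of refinements $1=Q_0\leftarrow Q_1\leftarrow Q_2\leftarrow\cdots$ is **generic** if for each refinement $G\to Q_n$ there are $m>n$ and a refinement $Q_m\to G$ over $Q_n$.

The proof is a back-and-forth argument in the manner of projective Fraïssé limits [IrS]. Its arithmetic content lies in three steps. Section 3 converts a formal difference of solutions of an embedding problem, over various extensions of $K$, into one solution over one extension. Ramification that cancels formally disappears in the process. The argument refines Moret-Bailly's method for Skolem problems [MoB].

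Section 4 deduces that, over extensions of degree prime to $\ell$, the only obstruction to solving an embedding problem with exactly prescribed ramification is abelian. The theorem of Harpaz and Wittenberg on zero-cycles [HaW] is of the same kind, but it controls only finitely many primes.

Section 5 deals with the class groups. Their sizes are not controlled. Instead we construct units which force the group extensions attached to them to split, after which they no longer affect the solvability of embedding problems. Class groups and unit groups with prescribed structure have been constructed in $\ell$-extensions by Ozaki [Oza] and Kataoka–Ozaki [KaO]. Here the degree has to remain prime to $\ell$.

## 1. Traces

Denote the maximal pro-$\ell$ quotient of a profinite group $\Gamma$ by $\Gamma(\ell)$.

*Remark 1.1: Tame local groups.* Let $F$ be a nonarchimedean local field whose residue field has order $q$ prime to $\ell$. If $q\not\equiv1\bmod\ell$, every homomorphism from $\mathrm{Gal}(F)$ to an $\ell$-group is unramified. Otherwise let $\ell^n$ be the $\ell$-part of $q-1$. Then $\mathrm{Gal}(F)(\ell)\cong\Delta_n$. One may take for $\tau$ any generator of inertia, and for $\sigma$ the $c$th power of any Frobenius element, where $c\in\mathbb Z_\ell^\times$ and $q^c=1+\ell^n$. In this case, if $F'/F$ is finite and separable, then $\mathrm{Gal}(F')(\ell)$ is an open subgroup of $\mathrm{Gal}(F)(\ell)$ whose index is the $\ell$-part of $[F':F]$. ∎

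*Construction 1.2: The trace.* Let $E\to Q$ be an epimorphism of finite groups with abelian kernel $A$, and let $\pi\colon\Gamma\to Q$ be a homomorphism. A **solution** on an open subgroup $U$ is a homomorphism $U\to E$ lifting $\pi$. Let $z=\sum m_i(U_i,\psi_i)$ be a formal sum of solutions with $\sum m_i(\Gamma:U_i)\equiv1$ modulo the exponent of $A$.

Put $X=\coprod\Gamma/U_i$. Pull $E$ back to an extension $\tilde E$ of $\Gamma$ by $A$, and push $\tilde E$ out along the inclusion of $A$ in $A^X$ as the constant functions. By Shapiro's lemma, the $\psi_i$ define a splitting of the new extension, unique up to conjugation. Now push out along
$$A^X\to A,\qquad f\mapsto\sum_i m_i\sum_{x\in\Gamma/U_i}f(x).$$
The composite $A\to A^X\to A$ is the identity, so we obtain a splitting of $\tilde E$. This is a solution $\mathrm{Tr}(z)$ on $\Gamma$. It is defined up to conjugation by $A$, and equalities involving traces are meant in that sense. The construction gives these rules:

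(1a) $\mathrm{Tr}$ commutes with morphisms of extensions of $Q$, and with pullback along homomorphisms $\Gamma'\to\Gamma$. (One pulls back $z$ by decomposing $X$ into $\Gamma'$-orbits.)

(1b) $\mathrm{Tr}(z)$ is unchanged if $(U:U')\cdot(U,\psi)$ is replaced by $(U',\psi|_{U'})$.

(1c) If all $U_i=\Gamma$ and $\psi_i=c_i\psi_0$ with cocycles $c_i$, then $\mathrm{Tr}(z)=(\sum m_ic_i)\psi_0$.

In particular, $\mathrm{Tr}(z)$ is trivial on a closed subgroup whenever $\pi$ and all terms of the pullback of $z$ are trivial there. ∎

## 2. Embedding Problems with Abelian Kernel

Every finite extension of $K$ in $M$ satisfies (H1)–(H3), with the same $M$ and $w$. Hence all results stated for $K$ apply to such extensions. Since $\ell$ is odd, archimedean places impose no conditions on embedding problems.

The next lemma is a variant of a standard argument; compare [Neu].

LEMMA 2.1: *Let $K\subseteq F\subseteq F_1\subseteq M$ with $F_1/K$ finite Galois. Let $E\to Q$ be an epimorphism of finite $\ell$-groups with abelian kernel $A$, and let $\pi\colon\mathrm{Gal}(F)\to Q$ be trivial on $\mathrm{Gal}(F_1)$. Let $\Sigma$ be a finite set of primes of $F$ containing those above $S$ and those where $\pi$ ramifies. For $v\in\Sigma$ let $\psi_v$ be a solution on $\mathrm{Gal}(F_v)$.*

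*Let $a_1,\dots,a_k$ generate the $\mathrm{Gal}(F)$-module $A$. Suppose $\gamma_ia_i=(1+\ell^{n_i})a_i$, where $n_i\ge w$ and $\gamma_i\in\mathrm{Gal}(F_1/F)$ has $\ell$-power order. Then there are primes $v_1,\dots,v_k\notin\Sigma$ and a solution $\psi$ on $\mathrm{Gal}(F)$ such that:*

(a) *The $v_i$ have degree one over distinct primes of $K$ that are unramified in $F_1$.*

(b) *$\psi$ is $A$-conjugate to $\psi_v$ at each $v\in\Sigma$, and is unramified outside $\Sigma\cup\{v_1,\dots,v_k\}$.*

(c) *For a suitable isomorphism $\Delta_{n_i}\cong\mathrm{Gal}(F_{v_i})(\ell)$, the element $\sigma$ acts on $F_1$ as $\gamma_i$, and $\psi(\tau)=a_i$.*

*Proof:* Choose $m\ge1$ with $\ell^mA=0$ and $\ell^{m-n_i}>\mathrm{ord}(\gamma_i)$ for all $i$. Put $A'=\mathrm{Hom}(A,\mu_{\ell^m})$ and $F_2=F_1(\mu_{\ell^m})$. By (H2), the prime-to-$\ell$ part of $\mathrm{Gal}(F_2/F_1)$ is nontrivial. It is normal in $\mathrm{Gal}(F_2/F)$ and fixes no nonzero element of $A'$. Therefore $H^1(\mathrm{Gal}(F_2/F),A')=0$, so

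(1) the restriction $H^1(F,A')\to\mathrm{Hom}(\mathrm{Gal}(F_2),A')$ is injective.

By Chebotarev's theorem, $H^1(F,A')$ satisfies the Hasse principle. By Poitou–Tate duality [NSW, §8.6], so does $H^2(F,A)$. Our problem is locally solvable everywhere, so it has a solution $\psi_0$. Add to $\Sigma$ the remaining primes where $\psi_0$ ramifies, and prescribe unramified solutions $\psi_v$ there. Write $\psi_v=c_v\psi_0$ for $v\in\Sigma$.

Let $\mathcal K$ be the finite group of classes in $H^1(F,A')$ that are unramified outside $\Sigma$. By the Poitou–Tate exact sequence, it suffices to find the $v_i$, and local classes $c_{v_i}$ with $c_{v_i}(\tau)=a_i$, such that
$$\sum_{v\in\Sigma}\langle c_v,\kappa\rangle+\sum_i\langle c_{v_i},\kappa\rangle=0\qquad\text{for all }\kappa\in\mathcal K. \tag{2}$$

Let $\Omega_i$ be the set of $g\in\mathrm{Gal}(F)$ that act on $F_1$ as $\gamma_i$ and on $\mu_{\ell^m}$ as $1+\ell^{n_i}$. By (H3), it is a coset of $\mathrm{Gal}(F_2)$. Identify $\mu_{\ell^m}$ with $\ell^{-m}\mathbb Z/\mathbb Z$. For $g\in\Omega_i\cup\mathrm{Gal}(F_2)$, the formula $\lambda_{i,g}(\kappa)=\kappa(g)(a_i)$ defines a character of $\mathcal K$. The $\lambda_{i,g}$ with $g\in\Omega_i$ fill a coset of the group $R_i=\{\lambda_{i,g}\mid g\in\mathrm{Gal}(F_2)\}$.

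Suppose all $R_i$ kill $\kappa$. Then the submodule $\kappa(\mathrm{Gal}(F_2))$ of $A'$ kills all $a_i$, so it is zero, and $\kappa=0$ by (1). Hence every character of $\mathcal K$ has the form $\sum_i\lambda_{i,g_i}$ with $g_i\in\Omega_i$. Apply this to $-\sum_{v\in\Sigma}\langle c_v,\cdot\rangle$.

Chebotarev's theorem over $K$ gives primes $v_i$ satisfying (a), whose Frobenius elements agree with $g_i$ on a large finite Galois extension of $K$. By Remark 1.1 and the choice of $m$, we may identify $\mathrm{Gal}(F_{v_i})(\ell)$ with $\Delta_{n_i}$ so that $\sigma$ acts on $F_1$ as $\gamma_i$. Since $\gamma_ia_i=(1+\ell^{n_i})a_i$, there is a class $c_{v_i}$ with $c_{v_i}(\tau)=a_i$. For the appropriate generator $\tau$ of inertia, the tame local pairing is $\langle c_{v_i},\kappa\rangle=\lambda_{i,g_i}(\kappa)$. This gives (2). ∎

We may always take $\gamma_i=1$ and $n_i$ large. The $v_i$ then lie over primes of $K$ that split completely in $F_1$. We call them **auxiliary primes**.

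## 3. From Cycles to Points

In Sections 3–5 we fix an epimorphism $\pi\colon\mathrm{Gal}(M/K)\to Q$ onto a finite $\ell$-group, and let $L$ be the fixed field of its kernel. Let $G\to Q$ be an epimorphism of finite $\ell$-groups with kernel $N$. Let $\Lambda$ be a $G$-lattice, that is, a $G$-module which is free of finite rank over $\mathbb Z$.

A **point** over $K$, or over a completion $K_v$, is a triple $(F,\varphi,u)$ in which:

(1a) $F$ is a finite separable extension of the base field.

(1b) $\varphi\colon\mathrm{Gal}(F)\to G$ lifts $\pi$. Thus $\varphi$ defines a $G$-Galois algebra $L_\varphi$ over $F$ together with an isomorphism $L_\varphi^N\cong L\otimes_KF$.

(1c) $u\colon\Lambda\to L_\varphi^\times$ is a $G$-homomorphism.

Points are considered up to isomorphism of these data. We omit $u$ when $\Lambda=0$. The degree of a point is that of $F$. A **cycle** is a formal integral combination of points. A cycle $z$ over $K$ has a localization $z_v$ over each $K_v$, of the same degree.

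Write $\mathrm{ram}(z_v)$ for the part of $z_v$ consisting of points with $\varphi$ ramified. Two local points are **congruent** if they have the same $(F,\varphi)$ and their $u$'s agree modulo principal units. A sequence of local points **converges** if $(F,\varphi)$ is eventually constant and $u$ converges. Both notions extend termwise to effective cycles.

For $v\notin S_0$, a point over $K_v$ is **good** if $\varphi$ is unramified, the values of $u$ are units, and, in case $v\in S$, the extension $F/K_v$ is unramified. For $v\in S_0$, it is **good** if $F=K_v$ and $\varphi$ is trivial. A cycle over $K$ is good at $v$ if all localizations of its points at $v$ consist of good points. In particular, a point is good at $S$ only if $F\subseteq M$ and $\varphi$ factors through $\mathrm{Gal}(M/F)$. The point $o=(L,1,1)$ is good everywhere.

PROPOSITION 3.1: *Let $T$ be a nonempty finite set of primes disjoint from $S$. Let $z_k^+,z_k^-$, $k\ge1$, be effective cycles over $K$, good outside $T$, with degrees independent of $k$. Suppose that for each $v\in T$ the localizations converge:*
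$$z^+_{k,v}\to c_v+y_v^+,\qquad z^-_{k,v}\to c_v+y_v^-,$$
*with $c_v,y_v^\pm$ effective. Let $m\ge1$, and let $K^*$ be a finite Galois extension of $K$ containing $L$. Then there is a point $x=(F,\varphi,u)$ such that:*

(a) *$x$ is good outside $T$, and $[F:K]\equiv\deg z_k^+-\deg z_k^-\bmod\ell^m$.*

(b) *For $v\in T$, the cycle $x_v$ is congruent to $y_v^+-y_v^-+\ell^m(r_vy_v^-+r'_vo_v)$ with positive integers $r_v,r'_v$.*

(c) *$F$ is linearly disjoint from $K^*$ over $K$, and $\varphi(\mathrm{Gal}(FK^*))=N$.*

*Proof:* We place the cycles on a curve and then move them in a linear system.

PART A: *A variety.* Replacing $\Lambda$ by $\Lambda\oplus\mathbb Z$ and $u$ by $(u,1)$, assume $\Lambda\ne0$. Let $\mathbb T=\mathrm{Hom}(\Lambda,\mathbb G_m)$. Let $\bar{\mathbb T}$ be the normal projective toric variety of a $G$-invariant lattice polytope of full dimension. Put $V=K[G]^3$ and $\tilde X=\mathbb P(V)\times\bar{\mathbb T}$. The group $Q$ acts on $\tilde X/N$; let $X$ be its twist by $\pi$.

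Let $X^\circ\subseteq X$ be the image of the set of smooth points of $\tilde X$ with trivial stabilizer in $G$. It is smooth, and its complement has codimension at least $2$. Let $\partial$ be the reduced image of $\mathbb P(V)\times(\bar{\mathbb T}\smallsetminus\mathbb T)$.

Given an $F$-point of $X^\circ$, choose $\tilde x\in\tilde X(F_s)$ above it. The equation $g(\tilde x)=\varphi(g)^{-1}\tilde x$, $g\in\mathrm{Gal}(F)$, defines a lift $\varphi$ of $\pi$. Off $\partial$, the second coordinate of $\tilde x$ defines $u$. Thus separable closed points of $X^\circ\smallsetminus\partial$ represent points in the sense of (1).

Conversely, let $(F,\varphi,u)$ be given. By Hilbert's Theorem 90, the possible first coordinates are the $F$-points of a dense open subset of a projective space over $F$. So they satisfy weak approximation.

To **move** a closed point over $K_v$ means to replace it by a nearby point with the same residue field. A small move preserves $\varphi$, the congruence class, and goodness.

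PART B: *A curve.* For $v\in T$ represent the terms of $c_v+y_v^++y_v^-+o_v$, repeated according to multiplicity, by distinct closed points over $K_v$. By weak approximation, represent the terms of $z_k^+$, $z_k^-$, and $o$ by distinct closed points over $K$ whose localizations converge to the chosen ones. Let $Z_k$ be their union. The $K_v$-points of the Hilbert scheme form a compact space. After passing to a subsequence, $Z_k$ therefore has a limit for each $v\in T$. That limit has length at most $2$ at every geometric point.

Embed $X$ in a projective space and consider forms of a fixed large degree. Those vanishing on a subscheme of the given length form a vector bundle over the Hilbert scheme. By Bertini's theorem [AlK], $\dim X-1$ general forms over $K_v$ that vanish on the limit cut out a smooth curve $C_{\infty,v}\subseteq X^\circ$ transversal to $\partial$. By weak approximation there are complete intersections $C_k\supseteq Z_k$ over $K$ converging to $C_{\infty,v}$ for all $v\in T$.

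For large $k$, the curve $C_k$ is smooth, lies in $X^\circ$, and is transversal to $\partial$. Its preimage in $\tilde X_{K_s}$ is smooth, and is connected as an intersection of ample divisors. So this preimage is irreducible. The genus $g_C$ of $C_k$ and the degree of $B_k=C_k\cap\partial\neq\emptyset$ do not depend on $k$.

If $K$ is a function field, fix $v_0\in S_0$ and demand in addition:

(2) Each closed point of $B_k$ has a $K_{v_0}$-rational point with trivial $\varphi$.

This can be arranged as follows. Since $\pi$ is trivial at $v_0$, each irreducible component of $\partial$ has a Zariski dense set of such points. Meeting every component transversally at such a point is a nonempty open condition at $v_0$. Hilbert's irreducibility theorem, which is compatible with weak approximation, allows us also to make $C_k$ meet each component in a single closed point.

Fix a large integer $r$. A **reserve** at $v$ is a reduced divisor obtained by slightly moving $r$ copies of $o_v$ along the curve. We take $r$ so large that a reserve with any two of its points removed has degree at least $2g_C+\deg B_k$. As usual, $\mathrm{Pic}(C,B)$ is the group of divisors prime to $B$, modulo divisors of functions equal to $1$ on $B$.

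Let $v\in T$, and let $c_k^\pm$ be the part of $z^\pm_{k,v}$ that converges to $c_v$. Choose reserves $E_k$ on $C_k$ converging to a reserve $E_\infty$ on $C_{\infty,v}$. Then $c_k^+-c_k^-+E_k$ converges to $E_\infty$. On the limit curve, $H^1(\mathcal O(E_\infty-B))=0$. By cohomology and base change, the constant function $1$ is a limit of functions in $H^0(\mathcal O(c_k^+-c_k^-+E_k))$ that equal $1$ on $B_k$. Hence
$$c_k^+-c_k^-\sim E'_k-E_k\quad\text{in }\mathrm{Pic}(C_k\otimes K_v,B_k),$$
where $E'_k$ is effective and converges to $E_\infty$.

Now fix a large $k$. Write $C=C_k$, $B=B_k$, and $z=z_k^+-z_k^-$, and regard $z$ and $o$ as divisors on $C$. For every prime $v$ we have effective divisors $D_v^\pm$ on $C_v=C\otimes K_v$ with these properties:

(3a) $z\sim D_v^+-D_v^-$ in $\mathrm{Pic}(C_v,B)$, and $D_v^-$ contains a reserve.

(3b) For $v\in T$, the divisor $D_v^\pm$ represents a cycle congruent to $y_v^\pm+ro_v$. For $v\notin T$, all its points are good.

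Indeed, for $v\notin T$ add the same reserve to $z_k^+$ and to $z_k^-$.

PART C: *Local divisors.* Choose a finite set $T_1\supseteq S\cup T$ outside which $K^*/K$ is unramified, $C$ has good reduction, $B$ is étale and disjoint from the closure of $Z_k$, the $N$-cover of $C$ is étale, and its map to $\mathbb T$ extends over the complement of $B$. For $v\notin T_1$, a separable closed point of $C_v$ is then good if its reduction avoids $B$.

Put $B_v=B\otimes K_v$, with one exception. In the function field case, let $b$ be the divisor on $C_{v_0}$ consisting of one point as in (2) for each closed point of $B$, and remove $b$ from $B_{v_0}$.

Let $O$ be the ring of $T_1$-integers of the étale algebra $K[B]$. In each factor of $K[B]$, the product $\prod_{v\in T_1}K_v[B_v]^\times$ omits a place that is archimedean or lies in $b$. By the unit theorem, its quotient by $O^\times$ is compact, though not necessarily Hausdorff. Each $\mathrm{Pic}^0(C_v)$ is compact as well. Consequently:

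(4) The image of $O^\times$ and any open subgroup of $\prod_{v\in T_1}\mathrm{Pic}^0(C_v,B_v)$ together generate a subgroup of finite index.

The Abel map to $\mathrm{Pic}(C_v,B_v)$ is smooth at a reserve. So small moves of the reserve in $D_v^-$ change its class by any element of some open subgroup $\mathcal U_v$.

Let $e=\deg o$. Put $A_v=eD_v^-+a_vo$, and add $eb$ if $v=v_0$. Choose the positive integers $a_v$ so that all $A_v$, $v\in T_1$, have the same degree $ae$. By (4) there are an arbitrarily large multiple $n$ of $\ell^m$ and an element $t\in O^\times$ with
$$n(A_v-ao)\in[t]+\mathcal U_v,\qquad v\in T_1 .$$
Here $[t]$ is the class of the divisor of a function whose restriction to $B_v$ is $t$. Put $D_0=z+nao$.

The divisor $D_v^+-D_v^-+nA_v$ is effective. Moving one reserve in it, we obtain a divisor $D_v$ in the class $D_0+[t]$. The Abel map remains smooth when any two points are frozen, by our choice of $r$. A further small move within the class therefore makes $D_v$ reduced. At $v_0$ we keep one copy of $b$ fixed during this move. Thus there is
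$$f_v\in H^0(C_v,\mathcal O(D_0)),\qquad \mathrm{div}(f_v)=D_v-D_0,\qquad f_v|_{B_v}=t .$$
In the function field case, $f_{v_0}$ vanishes on $b$.

PART D: *A global divisor.* For $v\notin T_1$, Riemann–Roch gives an integral section $f_v$ of $\mathcal O(D_0)$ with $f_v|_B=t$. We choose finitely many of these with care, at distinct primes that split completely in $K^*$. Let $T_2$ be the set of these primes.

At one prime of $T_2$, let the reduction of $f_v$ have an irreducible divisor of zeros. This is possible for large $n$, since on a curve over a finite field every ray class of large degree contains a prime divisor.

For each $\nu\in N$ use a large prime at which the reduction of $C$ has a rational point off $B$ with Frobenius $\nu$. Such a point exists by Weil's bound, since the cover is geometrically irreducible. Let the reduction of $f_v$ have a simple zero there.

Suppose first that $K$ is a number field. Apply strong approximation to the affine space $\{f\in H^0(C,\mathcal O(D_0))\mid f|_B=t\}$. It gives an $f$ that is integral outside $T_1$ and close to $f_v$ for $v\in T_1\cup T_2$.

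Now suppose that $K$ is a function field. By the compactness used in Part C, there are $\lambda_i\in K_{v_0}^\times$ with $|\lambda_i|\to\infty$, and $\varepsilon_i\in K[B]^\times$ that are units outside $v_0$, such that $\varepsilon_i/\lambda_i\to1$ on $B_{v_0}$ and $\varepsilon_i\to1$ at the other primes of $T_1\cup T_2$. By the product formula, $\varepsilon_i$ is bounded on $b$. Hence there are local sections $f_{v,i}$ with restriction $\varepsilon_it$ to $B$, integral outside $T_1$, such that
$$\lambda_i^{-1}f_{v_0,i}\to f_{v_0},\qquad f_{v,i}\to f_v\quad(v\in T_1\cup T_2,\ v\ne v_0).$$
Apply strong approximation to the vector space $H^0(C,\mathcal O(D_0-B))$. It gives a global $f$ with $f|_B=\varepsilon_it$, integral outside $T_1$, that approximates $f_{v,i}$ to a prescribed precision at these $v\ne v_0$. Moreover, $f-f_{v_0,i}$ may be taken in a compact set independent of $i$. For large $i$, the section $\lambda_i^{-1}f$ is then close to $f_{v_0}$.

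In both cases let $D=\mathrm{div}(f)+D_0$. It is disjoint from $B$, and its reduction avoids $B$ outside $T_1$. At $v\in T_1$ it is a small move of the reduced divisor $D_v$. By the first condition at $T_2$, it is a closed point that remains irreducible over $K^*$. Let $x=(F,\varphi,u)$ be the point it represents. Then (a) and (b) follow from (3b) and the definition of $A_v$. By the other conditions at $T_2$, the subgroup $\varphi(\mathrm{Gal}(FK^*))$ meets every conjugacy class of $N$. So it equals $N$. ∎

COROLLARY 3.2: *Let $\Lambda=0$. Let $z=z^+-z^-$ be a cycle of degree prime to $\ell$, with $z^\pm$ effective and good at $S$. Suppose $\mathrm{ram}(z_v)$ is effective for all $v$. Let $\Sigma$ be a finite set of primes outside $S$. Then there is a point $x$ of degree prime to $\ell$, good at $S$ and satisfying Proposition 3.1(c), with $\mathrm{ram}(x_v)=\mathrm{ram}(z_v)$ for all $v$. For $v\in\Sigma$, the cycle $x_v$ also contains the unramified part of $z_v^+$.*

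*Proof:* Use constant sequences, a large set $T\supseteq\Sigma$, and $c_v=\mathrm{ram}(z_v^-)$. ∎

## 4. Prescribed Ramification

In this section $\Lambda=0$. Suppose $v\notin S$ splits completely in $L$. For a homomorphism $\alpha\colon\mathrm{Gal}(K_v)\to N$ put $[\alpha]=\mathrm{ram}(K_v,\alpha)$. Thus $[\alpha]=0$ if $\alpha$ is unramified, and $[\alpha]$ depends only on the $N$-conjugacy class of $\alpha$.

Call a local cycle $y$ at $v$ **removable** if there is a cycle $z$ of degree $0$, good at $S$, with $\mathrm{ram}(z_v)=y$ and $\mathrm{ram}(z_{v'})=0$ for all $v'\ne v$. Removable cycles form a group.

LEMMA 4.1: *Suppose $\alpha$ and $\beta$ take values in an abelian subgroup $A$ of $N$. Then $[\alpha\beta]-[\alpha]-[\beta]$ is removable.*

*Proof:* Choose a prime $\mathfrak p$ of $L$ above $v$. Lemma 2.1 gives $\tilde\alpha\colon\mathrm{Gal}(L)\to A$ that equals $\alpha$ at $\mathfrak p$ and is trivial above $S$. It then gives $\tilde\beta\colon\mathrm{Gal}(L)\to A$ that equals $\beta$ at $\mathfrak p$, is trivial above $S$ and at the other ramified primes of $\tilde\alpha$, and has auxiliary primes only where $\tilde\alpha$ is trivial.

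At each prime other than $\mathfrak p$, either both maps are unramified or one of them is trivial. So we may take
$$z=(L,\tilde\alpha\tilde\beta)-(L,\tilde\alpha)-(L,\tilde\beta)+(L,1).\qquad\blacksquare$$

PROPOSITION 4.2: *Let $\Sigma$ be a finite set of primes, disjoint from $S$, containing those where $\pi$ ramifies. Let $d$ be a positive integer with $d\equiv1\bmod\ell|G|$. For $v\in\Sigma$ let $y_v$ be an effective cycle over $K_v$ of degree $d$. Suppose there is a solution $\psi\colon\mathrm{Gal}(K)\to G/[N,N]$ that is good outside $\Sigma$ and equals $\mathrm{Tr}(y_v)$ at each $v\in\Sigma$.*

*Then there is a point $x=(F,\varphi)$ of degree prime to $\ell$, good outside $\Sigma$ and satisfying Proposition 3.1(c), such that $x_v-y_v$ is effective and unramified for each $v\in\Sigma$.*

*Proof:* Let $N=N_1\ge N_2\ge\cdots$ be the lower central series. We prove the assertion for $G/N_c$ and the images of the $y_v$, by induction on $c\ge2$.

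PART A: *The case $c=2$.* By weak approximation and Krasner's lemma there is an extension $K_1/K$ of degree $d$, completely split at $S$, such that $K_1\otimes K_v$ is the algebra underlying $y_v$ for each $v\in\Sigma$. Lemma 2.1 gives a solution $\psi_1$ on $\mathrm{Gal}(K_1)$, trivial above $S$, with $(K_1,\psi_1)_v=y_v$ for $v\in\Sigma$. Its auxiliary primes lie over primes that split completely in $K_1L$.

Put $\psi_2=\mathrm{Tr}(K_1,\psi_1)$ and
$$z=(K_1,\psi_1)+(K,\psi)-(K,\psi_2).$$
By Construction 1.2, $z$ is good at $S$, and $\psi_2=\psi$ at each $v\in\Sigma$. Outside $\Sigma$, ramification occurs only below auxiliary primes. There
$$\mathrm{ram}(z_v)=\sum_{\mathfrak p|v}[\psi_{1,\mathfrak p}]-\Big[\prod_{\mathfrak p|v}\psi_{1,\mathfrak p}\Big],$$
which is removable by Lemma 4.1. Remove it and apply Corollary 3.2.

PART B: *From $c$ to $c+1$.* We may assume $N_{c+1}=1$. Then $N_c$ is central in $N$, and is generated by commutators $z_i=b_ia_ib_i^{-1}a_i^{-1}$ with $a_i,b_i\in N$.

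Let $(F,\bar\varphi)$ be a point as required for $G/N_c$. Lemma 2.1 lifts $\bar\varphi$ to $\varphi\colon\mathrm{Gal}(F)\to G$. We prescribe the lifts given by $y_v$ at the corresponding primes of $F$, and unramified lifts at the other primes above $\Sigma\cup S$, trivial above $S_0$. At the $i$th auxiliary prime, $\varphi$ is a map $\beta\colon\Delta_n\to N_c$ with $\beta(\tau)=z_i$, where we may take $\ell^n\ge|G|$.

Define $\alpha,\beta_0\colon\Delta_n\to N$ by
$$\alpha(\tau)=a_i,\qquad\beta_0(\tau)=z_i,\qquad\alpha(\sigma)=\beta_0(\sigma)=1 .$$
Then $\alpha\beta_0=b_i\alpha b_i^{-1}$, so $[\alpha\beta_0]=[\alpha]$. By Lemma 4.1, $[\beta_0]$ is removable. Since $\beta\beta_0^{-1}$ is unramified, the same lemma shows that $[\beta]$ is removable. Remove these terms from $(F,\varphi)$ and apply Corollary 3.2. ∎

## 5. Split Quotients

A **quotient** is a pair $(F,\varphi)$, where $F$ is a finite extension of $K$ in $M$ of degree prime to $\ell$, and $\varphi$ is an epimorphism of $\mathrm{Gal}(M/F)$ onto a finite $\ell$-group $G$. By Remark 1.1, the restrictions $\varphi_v$ at the ramified primes make $G$ a marked group. A quotient $(F',\varphi')$ **dominates** $(F,\varphi)$ if $F\subseteq F'$ and the restriction of $\varphi$ factors through $\varphi'$. The induced map of groups is then surjective.

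Let $L_\varphi^+$ be the maximal abelian $\ell$-extension of $L_\varphi$ in $M$ that is unramified outside the primes above the ramified primes of $\varphi$. Put $G^+=\mathrm{Gal}(L_\varphi^+/F)$, and let $\varphi^+\colon\mathrm{Gal}(M/F)\to G^+$ be the restriction map.

Let $\mathbf C$ be the idele class group of $L_\varphi$. Let $U=\prod U_{\mathfrak P}$ be the following group of ideles. At archimedean places and above $S_0$, the factor $U_{\mathfrak P}$ is the whole multiplicative group. Above the ramified primes of $\varphi$ it is the group of principal units. Elsewhere it is the group of units. The quotient of $\mathbf C$ by the image of $U$ is finite, and its $\ell$-part is $\mathrm{Ker}(G^+\to G)$.

*Definition 5.1:* The quotient $(F,\varphi)$ is **split** if $G^+\to G$ has a homomorphic section $s^+$ such that, at each ramified prime $v$, the maps $s^+\circ\varphi_v$ and $\varphi_v^+$ are conjugate under $\mathrm{Ker}(G^+\to G)$. ∎

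We use the following facts from class field theory ([ArT], [Tat]).

(1a) $H^1(D,\mathbf C)=0$ for each $D\le G$. The group $H^2(G,\mathbf C)$ is cyclic of order $|G|$, generated by the fundamental class. This is the class of the relative Weil group $W$, an extension of $G$ by $\mathbf C$.

(1b) The reciprocity map extends to a homomorphism $W\to\mathrm{Gal}(L_\varphi^{\rm ab}/F)$ with dense image. The local relative Weil groups map compatibly to $W$.

(1c) Since $|G|$ is odd, reciprocity induces an isomorphism $H^2(G,\mathbf C)\cong H^2(G,\mathrm{Gal}(L_\varphi^{\rm ab}/L_\varphi))$.

We also need units with prescribed local values, in extensions of bounded degree.

LEMMA 5.2: *Let $T$ be a finite set of primes of $L$ not above $S$, and let $\mathfrak p\in T$. Let $b\in L^\times$ have positive valuation at $\mathfrak p$ and be a unit at all other primes not above $S_0$. Let $\eta_1,\dots,\eta_r\in L_{\mathfrak p}$ be congruent to $1$ modulo $b$. Then there are étale $L$-algebras $F_k$, $k\ge1$, of constant degree and with all factors in $M$, and elements $x_k,\varepsilon_{k1},\dots,\varepsilon_{kr}\in F_k$, such that:*

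(a) *Outside $S_0$, the $\varepsilon_{ks}$ are units. So is $x_k$, except at one prime $\mathfrak q$ of local degree one over $\mathfrak p$.*

(b) *At each prime of $T$, the completion of $F_k$ is independent of $k$ and these elements converge. At $\mathfrak q$ we have $x_k\to b$ and $\varepsilon_{ks}\to\eta_s$.*

*Proof:* Fix a large even integer $n$. Consider
$$p_s=X^2+a_sX+1,\qquad q=X^n+q_{n-1}X^{n-1}+\cdots+q_1X+(b-1),\qquad f=1+q\,p_1\cdots p_r .$$
Then $f(0)=b$. If the coefficients are integral outside $S_0$, then in $L[X]/(f)$ the $p_s(X)$ are units outside $S_0$, and $X$ divides $b$ there. We prescribe the coefficients locally.

At $\mathfrak p$, the congruences allow integral coefficients with $p_s(b)=\eta_s$ and $f(b)=0$. The other roots of $f$ are then units. The function $f/(X(X-b)\prod p_s)$ has a simple pole at $0$, so it is separable. Adding a general integral multiple of $X(X-b)$ to $q$ therefore makes $f$ separable.

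At the other primes of $T$, and above $S\smallsetminus S_0$, take $a_s=0$ and choose $q$ integral so that the reduction of $f$ is irreducible. This is possible for large $n$ by Dirichlet's theorem for polynomials over finite fields [Ros, Chap. 4].

Above $S_0$, demand only that $|a_s|=\rho^{2s}$ and $|q_i|=\rho^{i(n-i)}$, with $\rho$ large. All sides of the Newton polygon of $f$ then have length one, so $f$ splits into distinct linear factors.

As $\rho$ grows, the last conditions define sets that contain arbitrarily large balls. Strong approximation therefore gives global polynomials $f_k$, integral outside $S_0$, which satisfy the conditions above $S$ and converge to the chosen polynomials at $T$. Put $F_k=L[X]/(f_k)$, $x_k=X$, and $\varepsilon_{ks}=p_s(X)$. Krasner's lemma gives (b). ∎

The next result turns a solution into a split one without changing its ramification. Write $Q^+$ and $\pi^+$ for the objects attached to $(K,\pi)$.

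PROPOSITION 5.3: *Let $\gamma\colon G\to Q^+$ be a homomorphism over $Q$. Let $(K_0,\varphi_0)$ be a point of degree prime to $\ell$, good at $S$. Suppose:*

(2a) *$(\varphi_0,\pi^+)$ maps $\mathrm{Gal}(K_0)$ onto $G\times_QQ^+$.*

(2b) *At each prime of $K_0$ where $\varphi_0$ ramifies, $\gamma\circ\varphi_0$ and $\pi^+$ are conjugate under $\mathrm{Ker}(Q^+\to Q)$.*

*Then there is a split quotient $(F,\varphi)$ with group $G$, lifting $\pi$, that has the same ramified local points as $(K_0,\varphi_0)$.*

*Proof:* Let $L_0=L_{\varphi_0}$, with $\mathbf C$, $U$, and $W$ as above. The aim is to represent the fundamental class of the new extension by ideles in the corresponding group $U$.

PART A: *A presentation of $G$.* Index the ramified primes of $\varphi_0$ by $j$, and choose a prime of $L_0$ above each. Let $D_j\le G$ be the decomposition group and $W_j$ the local relative Weil group. Choose a finitely generated free group $\Phi_j$ and a homomorphism $\omega_j\colon\Phi_j\to W_j$ that is surjective modulo principal units.

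Let $\Phi$ be the free product of the $\Phi_j$ and a further finitely generated free group. Extend the maps $\Phi_j\to D_j$ to an epimorphism $\Phi\to G$. Let $R$ be its kernel, $Y=R^{\rm ab}$, and $R_j=R\cap\Phi_j$. For any $G$-module $A$,

(3) $H^2(G,A)$ is $\mathrm{Hom}_G(Y,A)$ modulo restrictions of crossed homomorphisms $\Phi\to A$.

The class of an extension is obtained by lifting $\Phi\to G$ to it and restricting to $R$.

By Kurosh's theorem, $Y_{\rm loc}=\bigoplus_j\mathrm{Ind}_{D_j}^GR_j^{\rm ab}$ is a submodule of $Y$ with torsion-free quotient. The $\omega_j$ define a $G$-map $\omega_{\rm loc}$ from $Y_{\rm loc}$ to the ideles of $L_0$, supported above the ramified primes.

Choose a free $\mathbb Z[G]$-module $P$ with a finite basis $(e_i)$ and an epimorphism $P\to Y$. Let $\Lambda$ be the preimage of $Y_{\rm loc}$. We regard maps on $Y$ and $Y_{\rm loc}$ also as maps on $P$ and $\Lambda$. Since $P/\Lambda$ is a lattice, $\mathrm{Ext}^1_G(P/\Lambda,-)$ vanishes on cohomologically trivial modules. Hence:

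(4) Every $G$-map from $\Lambda$ to a cohomologically trivial module extends to $P$.

By (2a), $\mathbf C$ maps onto $\mathrm{Ker}(Q^+\to Q)$. Using (2b), we may therefore lift $\Phi\to G$ to $\omega\colon\Phi\to W$ so that $\omega|_{\Phi_j}$ is $\mathbf C$-conjugate to $\omega_j$, and so that $\Phi\to W\to Q^+$ equals $\Phi\to G\xrightarrow{\gamma}Q^+$. The restriction $\omega\colon Y\to\mathbf C$ represents the fundamental class. It agrees with $\omega_{\rm loc}$ on $Y_{\rm loc}$, and its values have trivial image in $Q^+$.

By (1c), some finite $\ell$-quotient $\hat G$ of $\mathrm{Gal}(L_0^{\rm ab}/K_0)$ is an extension of $G$ by an abelian group $A$ whose class $[\hat G]$ has order $|G|$. This extension is locally solvable. So Lemma 2.1 lifts $\varphi_0$ to a map $\xi_0\colon\mathrm{Gal}(K_0)\to\hat G$ that is good at $S$. We use $\hat G$ to keep track of the fundamental class.

PART B: *Ideles.* For each $i$ choose a prime $\mathfrak P_i$ of $L_0$ whose class modulo $U$ is that of $\omega(e_i)$. The relevant class field lies in $M$. By Chebotarev's theorem and (H2), we may thus assume that the norm of $\mathfrak P_i$ is not $1$ modulo $\ell$. We may also assume that the $\mathfrak P_i$ have local degree one over distinct primes of $K$ outside $S$, above which $\xi_0$ is unramified.

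Represent $\omega(e_i)$ by an idele $\beta(e_i)$ that is the product of a uniformizer at $\mathfrak P_i$ and an element of $U$. Extend $\beta$ to a $G$-map on $P$. Then
$$u_0=\beta/\omega_{\rm loc}\colon\Lambda\to L_0^\times$$
is a $G$-map into the principal ideles.

Let $\mathfrak p_i$ be the prime of $L$ below $\mathfrak P_i$. Since $\omega(e_i)$ has trivial image in $Q^+$, the order $h_i$ of $\mathfrak p_i$ in the $S_0$-class group of $L$ is prime to $\ell$. Let $b_i$ generate $\mathfrak p_i^{h_i}$. The unit group modulo $\mathfrak p_i^{h_i}$ has order prime to $\ell$. Choose $h\geq 1$ prime to $\ell$ such that, for each $i$, the number $h/h_i$ is a multiple of this order.

PART C: *A cycle.* We work with points for the group $\hat G$ and the lattice $\Lambda$. Let $x_0=(K_0,\xi_0,u_0^h)$.

At the prime of $K_0$ below $\mathfrak P_i$, the $G$-algebra is split. So the component of $\beta^h$ there is a tuple $(\theta_1,\dots,\theta_r)$ of elements of $L_{\mathfrak p_i}^\times$, where $r$ is the $\mathbb Z$-rank of $P$. By the choice of $h$, it has the form
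$$(b_i^{h/h_i}\eta_1,\eta_2,\dots,\eta_r),\qquad\eta_s\equiv1\bmod b_i .$$

Lemma 2.1 gives $\xi_i\colon\mathrm{Gal}(L)\to A$, trivial above $S$, whose restriction at $\mathfrak p_i$ is that of $\xi_0$ at $\mathfrak P_i$. Let $T$ be a nonempty finite set of primes of $K$ outside $S$, containing those below the $\mathfrak P_i$ and below the ramified primes of $\xi_0$ and the $\xi_i$. Apply Lemma 5.2 to $\mathfrak p_i$ and the primes above $T$. It gives algebras $F_{ik}$ and tuples
$$(x_k^{h/h_i}\varepsilon_{k1},\varepsilon_{k2},\dots,\varepsilon_{kr}).$$
Each tuple is a $G$-map $\beta_{ik}$ from $P$ to the multiplicative group of the split $G$-algebra over $F_{ik}$. Put
$$z_k^-=\sum_i(F_{ik},\xi_i,\beta_{ik}|_\Lambda),\qquad z_k^+=x_0+\sum_i[F_{ik}:L]\cdot o .$$
These cycles are good outside $T$ and converge at $T$. The difference of their degrees is $[K_0:K]$. The component of the $i$th term of $z_k^-$ at $\mathfrak q$ converges to the component of $x_0$ below $\mathfrak P_i$. We take these components as the common parts $c_v$.

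Apply Proposition 3.1 with $\ell^mA=0$. It gives a point $x=(F,\xi,u)$ of degree prime to $\ell$. Let $\varphi$ be the composite of $\xi$ with $\hat G\to G$. Then $(F,\varphi)$ is a quotient. The $G$-components of $z_k^-$ and $o$ are trivial. Hence $\varphi$ has exactly the ramified local points of $\varphi_0$.

Let $\mathbf C'$, $U'$, and $W'$ be the objects attached to $L_\varphi/F$. Since the ramified local points are the same, $\omega_j$ and $\omega_{\rm loc}$ make sense for this extension too.

PART D: *The fundamental class of $L_\varphi/F$.* A **decoration** of one of the local points considered above is a $G$-map $\delta$ from $P$ to the multiplicative group of its $G$-algebra, with $\delta|_\Lambda=u\cdot\omega_{\rm loc}^h$. Here $u$ is the third component of the local point, and $\omega_{\rm loc}$ is read as $1$ unless the $G$-component is ramified. By local reciprocity, the $\hat G$-component gives a $G$-map from that multiplicative group to $A$. Its composite with $\delta$ is the **symbol** of the decorated point, an element of $\mathrm{Hom}_G(P,A)$.

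Decorate the localizations of $x_0$ by $\beta^h$, those of $z_k^-$ by the $\beta_{ik}$, and those of $o$ by $1$. Symbols outside $T$ vanish. The symbols of $x_0$ add up to $h\,\xi_{0*}\omega$, where $\xi_{0*}\colon\mathbf C\to A$ is induced by $\xi_0$. The symbols of $z_k^-$ add up to $0$ by Artin reciprocity, because the $\beta_{ik}$ are principal.

In the limit, the two copies of $c_v$ carry the same decoration. Therefore the symbols of the cycles $y_v^+-y_v^-$, $v\in T$, add up to $h\,\xi_{0*}\omega$. All decorations on $y_v^\pm$ have unit values, and principal unit values where the $G$-component is ramified.

Now decorate the localizations of $x$. Above $T$, principal units are uniquely $\ell$-divisible. By (4) and Proposition 3.1(b), we may choose decorations that agree modulo principal units with those on $y_v^\pm$ and $o_v$. This leaves the symbols unchanged.

At every place not above $T$, including the archimedean ones, $u$ takes values in the corresponding factor of $U'$. That factor is cohomologically trivial: it is induced, or it is the unit group of an unramified algebra. By (4) we may choose a decoration in it, and its symbol is $0$.

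Together these decorations form a $G$-map $\beta'\colon P\to U'$ with $\beta'|_\Lambda=u\,\omega_{\rm loc}^h$. Since $u$ is principal, $\beta'$ induces a map $\bar\beta'\colon Y\to\mathbf C'$ such that:

(5a) $\bar\beta'(Y)$ lies in the image of $U'$.

(5b) $\bar\beta'=\omega_{\rm loc}^h$ on $Y_{\rm loc}$.

(5c) $\xi_*\bar\beta'=h\,\xi_{0*}\omega$.

For (5c) we used Proposition 3.1(b) and $\ell^mA=0$. By (1b), both $\xi_{0*}$ and $\xi_*$ send the fundamental class to $[\hat G]$. This class has order $|G|$, so $\xi_*$ is injective on $H^2(G,\mathbf C')$. By (5c), $\bar\beta'$ represents $h$ times the fundamental class of $L_\varphi/F$.

PART E: *The section.* Push $W'$ out to an extension $W''$ of $G$ by $\mathbf C'\otimes\mathbb Z_{(\ell)}$. The map $W'\to G^+$ factors through $W''$. By (3), there is a lift $\omega'\colon\Phi\to W''$ of $\Phi\to G$ whose restriction to $Y$ is $\bar\beta'\otimes h^{-1}$. By (5a), the composite $\Phi\to G^+$ kills $R$. It therefore defines a section $s^+\colon G\to G^+$.

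By (5b), $\omega'|_{\Phi_j}$ and $\omega_j$ agree on $R_j$. So they differ by a $1$-cocycle of $D_j$ with values in $\mathbf C'\otimes\mathbb Z_{(\ell)}$. By (1a), they are conjugate under this group. Principal units have trivial image in $G^+$, and $\Phi_j$ maps onto $W_j$ modulo principal units. Hence $s^+\circ\varphi$ and $\varphi^+$ are conjugate under $\mathrm{Ker}(G^+\to G)$ at the $j$th ramified prime. Thus $(F,\varphi)$ is split. ∎

COROLLARY 5.4: *Every quotient is dominated by a split quotient.*

*Proof:* We may assume the quotient is $(K,\pi)$. Apply Corollary 3.2 with $G=Q^+$, $z=(K,\pi^+)$, and $K^*=L_\pi^+$. The resulting point satisfies (2a), and (2b) with $\gamma=\mathrm{id}$. Now apply Proposition 5.3. ∎

## 6. Sylow Subgroups as Limits of Generic Sequences

The next two results show that the marked groups occurring above a split quotient are exactly the refinements of its own marked group.

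LEMMA 6.1: *Suppose $(F,\varphi)$, with group $G$, dominates a split quotient $(K,\pi)$, with group $Q$. Then $G\to Q$ is a refinement.*

*Proof:* Let $\Sigma$ be the set of ramified primes of $\pi$. Choose $r>0$ with $d=r[F:K]\equiv1\bmod\ell|G|$. For $v\in\Sigma$ and a prime $\mathfrak p$ of $F$ above $v$, put $U_{\mathfrak p}=\mathrm{Gal}(F_{\mathfrak p})(\ell)$, and let $m_{\mathfrak p}$ be the prime-to-$\ell$ part of $[F_{\mathfrak p}:K_v]$. By Remark 1.1,
$$z_v=\sum_{\mathfrak p|v}rm_{\mathfrak p}\,(U_{\mathfrak p},\varphi_{\mathfrak p})$$
is a cycle for $\pi_v$ of degree $d$. Let the $t'_k$ be the restrictions of $\varphi$ at its ramified primes not above $\Sigma$. Then (1a)–(1c) of the Introduction hold.

Let $\psi\colon\mathrm{Gal}(K)\to G/N^*$ be the trace of $r\cdot(F,\varphi\bmod N^*)$. By Construction 1.2, $\psi$ is unramified outside $\Sigma$, trivial at $S_0$, and equal to $\mathrm{Tr}(z_v)$ at $v\in\Sigma$. Its restriction to $\mathrm{Gal}(L)$ has abelian image. Hence $\psi=\gamma\circ\pi^+$ for some $\gamma\colon Q^+\to G/N^*$ over $Q$. If $s^+$ is a section as in Definition 5.1, then $s=\gamma\circ s^+$ satisfies (1d) of the Introduction. ∎

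PROPOSITION 6.2: *Let $(K,\pi)$ be a split quotient with marked group $Q$, and let $\rho\colon G\to Q$ be a refinement. Then $(K,\pi)$ is dominated, via $\rho$, by a split quotient with marked group $G$.*

*Proof:* Let $d$, $z_j$, $t'_k$, and $s$ be as in the definition of a refinement, and let $s^+\colon Q\to Q^+$ be as in Definition 5.1. Multiplying $d$ and all $m_{ji}$ by $1+\ell|G|$, assume $d>1$.

Let $v$ be the ramified prime of $\pi$ with index $j$. Each $U_{ji}$ corresponds to an $\ell$-extension of $K_v$. Take its unramified extension of degree $m_{ji}$ and equip it with $t_{ji}$. These points form an effective cycle $y_v$ of degree $d$. By Construction 1.2, $\mathrm{Tr}(y_v)=\mathrm{Tr}(z_j)$.

Apply Lemma 2.1 to $s\circ\pi$ and the epimorphism $G/[N,N]\to G/N^*$, with $F=K$ and $F_1=L_\pi^+$. Its kernel is generated as a module by the images $a_k$ of the $t'_k(\tau)$. Use the integers $n'_k$ and the elements $\gamma_k=s^+(\rho(t'_k(\sigma)))$. Prescribe $\mathrm{Tr}(y_v)$ at the ramified primes of $\pi$, as (1d) of the Introduction permits, and good solutions at $S$.

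We obtain a solution $\psi\colon\mathrm{Gal}(K)\to G/[N,N]$ and primes $v_k$ with $\mathrm{Gal}(K_{v_k})(\ell)=\Delta_{n'_k}$. At $v_k$, the map $t'_k$ lifts $\pi$, and $s^+\circ\rho\circ t'_k=\pi^+$. Moreover, $t'_k$ agrees with $\psi$ on $\tau$ modulo $[N,N]$. So $\psi=c\,t'_k$ there, with $c$ an unramified cocycle.

Choose unramified lifts $t_0,t_1\colon\Delta_{n'_k}\to G$ of $\pi$ with $t_1\equiv c\,t_0$ modulo $[N,N]$. Then
$$y_{v_k}=(K_{v_k},t'_k)+(K_{v_k},t_1)+(d-2)(K_{v_k},t_0)$$
is effective, has degree $d$, and has trace $\psi$.

Proposition 4.2, with $K^*=L_\pi^+$, now gives a point $(K_0,\varphi_0)$ whose ramified local points form the marking of $G$. It satisfies the hypotheses of Proposition 5.3 with $\gamma=s^+\circ\rho$. That proposition gives the required split quotient. ∎

THEOREM 6.3: *Let $(Q_n)$ be a generic sequence. Then every $\ell$-Sylow subgroup of $\mathrm{Gal}(M/K)$ is isomorphic to $\varprojlim Q_n$.*

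*Proof:* Write $M$ as the union of an increasing sequence of finite Galois extensions $M_i$ of $K$. We construct integers $0=n_0<n_1<\cdots$ and split quotients $(K_i,\pi_i)$ with marked groups $Q_{n_i}$, each dominating the preceding one via the map in the sequence. Start with the trivial quotient over $K_0=K$.

Given $(K_i,\pi_i)$, choose an $\ell$-Sylow subgroup of $\mathrm{Gal}(M_iL_{\pi_i}/K_i)$. It defines a quotient, over its fixed field, which dominates $(K_i,\pi_i)$. By Corollary 5.4, that quotient is dominated by a split one, with marked group $G$. By Lemma 6.1, $G\to Q_{n_i}$ is a refinement. Genericity gives a refinement $Q_{n_{i+1}}\to G$ over $Q_{n_i}$. Proposition 6.2 realizes it by a split quotient $(K_{i+1},\pi_{i+1})$.

Put $E=\bigcup K_i$. Then $[E:K]$ is prime to $\ell$, so each $\pi_i$ maps $\mathrm{Gal}(M/E)$ onto $Q_{n_i}$. An element in the kernel of $\pi_{i+1}$ fixes $M_i$. Therefore $\mathrm{Gal}(M/E)\cong\varprojlim Q_n$. This is a pro-$\ell$ subgroup of index prime to $\ell$, so it is an $\ell$-Sylow subgroup. All others are conjugate to it. ∎

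THEOREM 6.4: *Generic sequences exist for every $w\ge1$. The isomorphism type of their inverse limit depends only on $\ell$ and $w$, and it determines $w$.*

*Proof:* Choose $(K,S,S_0)$ with invariant $w$, as in the Introduction. We construct a tower of split quotients $(K_n,\pi_n)$, starting with the trivial one. By Lemma 6.1, their marked groups $Q_n$ will form a sequence of refinements.

Each $Q_n$ has countably many refinements up to isomorphism. We arrange to treat each of them at some stage $m\ge n$. To treat $G\to Q_n$, realize it by a split quotient $(F,\varphi)$ dominating $(K_n,\pi_n)$ (Proposition 6.2). Some factor of $F\otimes_{K_n}K_m$ has degree prime to $\ell$. After conjugating $(F,\varphi)$ over $(K_n,\pi_n)$, we may assume this factor is $FK_m$.

The pair $(\varphi,\pi_m)$ defines a quotient over $FK_m$. Let $(K_{m+1},\pi_{m+1})$ be a split quotient dominating it. By Lemma 6.1, $Q_{m+1}\to G$ is a refinement, and it lies over $Q_n$. So the sequence is generic. By Theorem 6.3, all generic sequences have isomorphic limits $\Gamma_{\ell,w}$.

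Finally, we show that $w$ is the largest $m$ such that every character $\Gamma_{\ell,w}\to\mathbb Z/\ell\mathbb Z$ lifts to $\mathbb Z/\ell^m\mathbb Z$. Regard $\Gamma_{\ell,w}$ as a Sylow subgroup of $\mathrm{Gal}(M/K)$. A character extends to $\mathrm{Gal}(M/F)$ for some finite $F/K$ of degree prime to $\ell$. Since $\Delta_n^{\rm ab}=\mathbb Z/\ell^n\mathbb Z\times\mathbb Z_\ell$, it lifts locally to $\mathbb Z/\ell^w\mathbb Z$. By Lemma 2.1 it lifts on $\mathrm{Gal}(M/F)$.

On the other hand, Lemma 2.1 gives a character of $\mathrm{Gal}(M/K)$ that is ramified at a prime with local group $\Delta_w$. Every extension of degree prime to $\ell$ has a prime of local degree prime to $\ell$ above it. There the character does not lift to $\mathbb Z/\ell^{w+1}\mathbb Z$. Hence its restriction to the Sylow subgroup does not lift either. ∎

Theorems 6.3 and 6.4 together give the Main Theorem. We conclude with two consequences, which show how little arithmetic the Sylow subgroups retain.

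COROLLARY 6.5: *The group $\Gamma_{\ell,w}$ is isomorphic to each of its open subgroups.*

*Proof:* An open subgroup of a Sylow subgroup of $\mathrm{Gal}(M/K)$ is a Sylow subgroup of $\mathrm{Gal}(M/F)$ for some finite extension $F$ of $K$ in $M$. Apply Theorem 6.3 to $F$. ∎

COROLLARY 6.6: *Let $(K,S,S_0)$ and $(K',S',S_0')$ have the same invariant $w$. Let $(K,\pi)$ and $(K',\pi')$ be split quotients with the same marked group. Then there are $\ell$-Sylow subgroups $P\le\mathrm{Gal}(M/K)$ and $P'\le\mathrm{Gal}(M'/K')$ and an isomorphism $\theta\colon P\to P'$ with $\pi'\circ\theta=\pi|_P$.*

*Proof:* Enlarge the quotient on one side to a split one, as in the proof of Theorem 6.3. By Lemma 6.1 and Proposition 6.2, its marked group can be realized compatibly on the other side. Alternate the sides and pass to the limit. ∎

*Example 6.7:* Let $\ell=3$, and let $M$ be the maximal extension of $\mathbb Q$ unramified at $3$. For $p=7$ and $p=13$, the maximal $3$-extension of $\mathbb Q$ unramified outside $p$ is cubic. So the cubic characters of conductors $7$ and $13$ define split quotients. Each is marked by one ramified map $\Delta_1\to\mathbb Z/3\mathbb Z$, and all such maps are equivalent under $\mathrm{Aut}(\Delta_1)$. By Corollary 6.6, a $3$-Sylow subgroup of $\mathrm{Gal}(M/\mathbb Q)$ has an automorphism that carries the character of conductor $7$ to the character of conductor $13$. ∎
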